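\documentclass{amsart}

\usepackage{amssymb,amsmath,amsfonts}
\usepackage{a4wide}

\newcommand{\alg}[1]{\mathbf{#1}}
\newcommand{\cop}[1]{\mathbb{#1}}
\newcommand{\srt}[1]{\mathsf{#1}}
\newcommand{\imp}{\Rightarrow}
\newcommand{\eq}{\approx}
\newcommand{\Ug}{\mathbb{U}}
\newcommand{\Qg}{\mathbb{Q}}
\newcommand{\Vg}{\mathbb{V}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\start}{start}
\DeclareMathOperator{\step}{step}
\DeclareMathOperator{\out}{out}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Deciding Finite Bases for Admissibility}
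\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a finite algebra generate a congruence-distributive variety, as does any finite algebra with a lattice reduct. It is shown that a finite set of quasi-identities can be computed from the algebra that is a basis for the admissible quasi-identities whenever any finite basis exists. It is also decidable whether the variety has such a finite basis, and whether the quasi-identities of the algebra itself are finitely based. For arbitrary finite algebras, all of these statements fail. The existence of a finite basis is $\Sigma^0_2$-complete both for admissible quasi-identities and for admissible clauses, and the quasiequational version of Tarski's finite basis problem is undecidable.
\end{abstract}

\maketitle

\section{Introduction}

A rule is admissible for a logical system, in the sense of Lorenzen~\cite{Lor55}, if the theorems of the system are closed under all of its instances. The admissible rules of a system are usually described by giving a basis, that is, a set of admissible rules from which the others can be derived. Even when the system is defined by a single finite algebra, there may be no finite basis. For example, finite bases are known for certain families of tabular modal logics~\cite{Rim96,Ryb97}, but Rybakov has found tabular modal logics that do not even have an independent one~\cite{Ryb95}.

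In algebraic terms, rules are quasi-identities, multiple-conclusion rules are clauses, and admissibility in a quasivariety is validity in its free algebra of countably infinite rank. Cabrer and Metcalfe~\cite{CM15} proposed natural dualities as a method for finding bases when the quasivariety is generated by a finite algebra. They obtained finite bases for bounded distributive lattices, Stone algebras, and De~Morgan and Kleene algebras and lattices. In each case a condition on dual spaces is found and then matched with axioms by a separate argument, and the method does not say when such axioms exist. Later work has supplied small algebras for testing admissibility~\cite{CFMP18,CP18}, continuing~\cite{MR13}, and bases for further individual varieties, such as pseudocomplemented distributive lattices~\cite{CaM24}.

Since the admissible quasi-identities are in this setting just the quasi-identities of a finite free algebra, the existence of a finite basis is tied to two older questions. Belkin~\cite{Bel78} found a finite lattice whose quasi-identities have no finite basis, and Gorbunov and Smirnov~\cite{GS79} asked which finite lattices have one. After McKenzie proved that Tarski's finite basis problem for identities is undecidable~\cite{McK96b}, it was asked whether the same holds for quasi-identities (see~\cite{JMM02,MM04}). Sufficient conditions for a finite basis are given in~\cite{Pig88,MM04,DMMN09}, and the second question is translated into equational logic in~\cite{Jac08}, but to our knowledge both have remained open.

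The goal of this paper is to determine how far the search for finite bases can be made algorithmic. For a finite algebra $\alg{A}$ generating a congruence-distributive variety, we compute a finite set of quasi-identities that is a basis for the admissible quasi-identities whenever there is a finite basis. We also decide whether there is one, for the variety generated by $\alg{A}$ and for every finitely axiomatizable quasivariety generating this variety (Theorem~\ref{t:adm}). This covers all finite algebras with a lattice reduct, so it applies to all the case studies of~\cite{CM15,CFMP18,CP18} and to all tabular modal and intermediate logics. No duality is assumed. The same proof decides whether the quasi-identities of $\alg{A}$ are finitely based, which answers the question of Gorbunov and Smirnov in algorithmic form (Theorem~\ref{t:qbasis}).

We then show that congruence-distributivity cannot be dropped. For arbitrary finite algebras, the existence of a finite basis of admissible quasi-identities, or of admissible clauses, is $\Sigma^0_2$-complete, and Tarski's problem for quasi-identities is undecidable (Theorem~\ref{t:undec}). Indeed, no algorithm finds a finite basis even in those cases where one exists (Corollary~\ref{c:nosearch}).

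Section~\ref{s:prelim} collects the required facts on quasivarieties and admissibility. Section~\ref{s:cd} contains the positive results. Section~\ref{s:general}, which can be read independently, contains the negative results and ends with the cases that we leave open.

\section{Preliminaries}\label{s:prelim}

We refer to~\cite{BS81} for universal algebra and to~\cite{Soa87} for the arithmetical hierarchy. Languages are finite and algebras are non-empty.

\subsection{Universal Algebra}

A \emph{clause} $\Sigma\imp\Delta$ is a pair of finite sets of identities, read as saying that the conjunction of $\Sigma$ implies the disjunction of $\Delta$. It is a \emph{quasi-identity} if $|\Delta|=1$. We write $\Vg(\alg{A})$, $\Qg(\alg{A})$, and $\Ug(\alg{A})$ for the variety, quasivariety, and universal class generated by $\alg{A}$. If $\alg{A}$ is finite, then $\Qg(\alg{A})=\cop{ISP}(\alg{A})$, and the free algebra $\F(k)$ of $\Vg(\alg{A})$ on $k$ generators is finite and computable from $\alg{A}$. A set of clauses \emph{axiomatizes $\U$ relative to $\Q$} if $\U$ consists of the members of $\Q$ that satisfy it.

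Let $\alg{A}$ be finite and let $\U\subseteq\Vg(\alg{A})$ be a universal class. For $k\ge 1$, let $\U^{(k)}$ be the class of algebras all of whose $k$-generated subalgebras belong to $\U$. Fix one term representing each element of $\F(k)$, and let $\Lambda_k(\U)$ be the finite set of clauses built from these terms that are valid in $\U$. When $\U$ is a quasivariety, we include only quasi-identities. The following criterion is standard.

\begin{lemma}\label{l:local}
For any quasivariety $\Q$ with $\U\subseteq\Q\subseteq\Vg(\alg{A})$, the following are equivalent:
\begin{itemize}
\item[{\rm (i)}] $\U$ is finitely axiomatizable relative to $\Q$.
\item[{\rm (ii)}] For some $k$, every finite member of $\Q\cap\U^{(k)}$ is in $\U$.
\end{itemize}
Moreover, if {\rm (ii)} holds for $k$, then $\Lambda_k(\U)$ axiomatizes $\U$ relative to $\Q$.
\end{lemma}
\begin{proof}
For (i) $\Rightarrow$ (ii), let $k$ bound the number of variables in the axioms. Conversely, suppose that $\F(k)/\theta\notin\U$. The clause whose premises are the pairs in $\theta$ and whose conclusions are the remaining pairs fails in a member of $\Vg(\alg{A})$ exactly when $\F(k)/\theta$ embeds into it. So this clause is valid in $\U$, and if $\U$ is closed under products, one of its conclusions suffices. Hence every member of $\Q$ satisfying $\Lambda_k(\U)$ is in $\U^{(k)}$. Given (ii), its finitely generated subalgebras are in $\U$, and so is the algebra itself.
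\end{proof}

A variety is \emph{congruence-distributive} if its members have distributive congruence lattices. This holds whenever they have lattice reducts. We use two classical theorems about a finite algebra $\alg{A}$ for which $\Vg(\alg{A})$ is congruence-distributive:
\begin{itemize}
\item Every subdirectly irreducible member of $\Vg(\alg{A})$ is in $\cop{HS}(\alg{A})$ (J\'onsson~\cite{Jon67}).
\item $\Vg(\alg{A})$ is finitely axiomatizable (Baker~\cite{Bak77}).
\end{itemize}
We also need a quantitative form of J\'onsson's argument.

\begin{lemma}\label{l:support}
Let $\alg{B}$ have a distributive congruence lattice, and let $h$ and $f_i$ $(i\in I)$ be finitely many homomorphisms with domain $\alg{B}$. If $\bigcap_{i\in I}\ker f_i\subseteq\ker h$ and $|\im h|\le d$, then $\bigcap_{i\in J}\ker f_i\subseteq\ker h$ for some $J\subseteq I$ with $|J|<d$.
\end{lemma}
\begin{proof}
Let $\theta=\ker h$. By distributivity, $\theta=\bigcap_{i\in I}(\theta\vee\ker f_i)$. Take a minimal $J\subseteq I$ giving the same intersection. Intersecting these congruences one at a time produces a strictly descending chain from $B^2$ to $\theta$. As $\theta$ has at most $d$ classes, $|J|<d$.
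\end{proof}

\subsection{Admissibility}

Let $\F_\Q$ be the free algebra of a quasivariety $\Q$ on countably infinitely many generators. It depends only on $\Vg(\Q)$. A clause is \emph{admissible} in $\Q$ iff it is valid in $\F_\Q$ \cite[Theorem~2]{CM15}. As in~\cite{CM15}, a \emph{basis for the admissible quasi-identities} of $\Q$ is a set of quasi-identities axiomatizing $\Qg(\F_\Q)$ relative to $\Q$, and a \emph{basis for the admissible clauses} is a set of clauses axiomatizing $\Ug(\F_\Q)$ relative to $\Q$.

\begin{lemma}\label{l:free}
Let $\Vg(\Q)=\Vg(\alg{A})$ for a finite algebra $\alg{A}$.
\begin{itemize}
\item[{\rm (a)}] $\Qg(\F_\Q)=\Qg(\F(|A|))$.
\item[{\rm (b)}] A finite algebra $\alg{B}$ is in $\Ug(\F_\Q)$ iff it embeds into $\F(n)$, where $n=|A|^{|B|^2}$.
\end{itemize}
In particular, membership of finite algebras in both classes is decidable, uniformly in $\alg{A}$.
\end{lemma}
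\begin{proof}
(a) $\F(|A|)$ embeds into $\F_\Q$ and maps onto $\alg{A}$. So it generates $\Vg(\alg{A})$, and $\F_\Q\in\Qg(\F(|A|))$.

(b) By~\cite[Section~3.3]{CM15}, $\alg{B}\in\Ug(\F_\Q)$ iff $\alg{B}$ embeds into some $\F(l)$. In that case, choose at most $|B|^2$ homomorphisms $\F(l)\to\alg{A}$ separating the elements of $\alg{B}$. Identifying the generators on which they all agree gives a homomorphism $\F(l)\to\F(n)$ that is one-to-one on $\alg{B}$.
\end{proof}

\section{Congruence-Distributive Varieties}\label{s:cd}

Throughout this section, $\alg{C}$ is a non-trivial finite algebra such that $\V=\Vg(\alg{C})$ is congruence-distributive, and $\R=\Qg(\alg{C})$. We set
\[
c=|C|,\qquad s=c^c,\qquad m=(2s+1)(c+2).
\]
Our aim is to show that $\R$ can fail to be finitely axiomatizable in only one way: a single algebra, copied along the edges of a large complete graph, expresses the pigeonhole principle. More precisely, we define the notion of an obstruction and prove the following:
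\begin{itemize}
\item If $\R\subseteq\Q\subseteq\V$, then $\R$ is finitely axiomatizable relative to the quasivariety $\Q$ iff $\Q$ contains no obstruction, and in that case a computable number of variables suffices (Lemma~\ref{l:criterion}).
\item If $\V$ contains an obstruction, then it contains one with at most $s^{s+3}$ elements (Lemma~\ref{l:small}).
\end{itemize}
The strategy is suggested by the connection between homomorphism dualities and subdivided cliques found for graphs by Ne\v{s}et\v{r}il and Ossona de Mendez~\cite{NO12}, and the copying is dual to the edge replacement construction of graph theory (see~\cite{HN04}).

\subsection{Points and Covers}

Fix a finite set $\K$, containing $\alg{C}$, of representatives for the isomorphism types in $\cop{HS}(\alg{C})$. A \emph{point} of a finite algebra $\alg{B}\in\V$ is a homomorphism from $\alg{B}$ to a member of $\K$. Points take over the role of the elements of the dual space in~\cite{CM15}. By J\'onsson's theorem, the points of $\alg{B}$ separate its elements.

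A \emph{cover} is a homomorphism $\pi\colon\alg{E}\to\alg{K}$, not necessarily onto, where $\alg{K}\in\K$ and $\alg{E}\le\alg{C}^j$ for some $0\le j<c$. There are finitely many covers, each has $|E|\le s$, and every member of $\K$ is the codomain of one. A point $y$ of $\alg{B}$ \emph{lifts along} $\pi$ if $y=\pi\circ h$ for some homomorphism $h\colon\alg{B}\to\alg{E}$. We call $y$ \emph{good} if it lifts along some cover, and \emph{bad} otherwise.

\begin{lemma}\label{l:good}
Let $\alg{B},\alg{B}'\in\V$ be finite and let $y$ be a point of $\alg{B}$.
\begin{itemize}
\item[{\rm (a)}] If $y$ is good, then so is $y\circ f$ for each homomorphism $f\colon\alg{B}'\to\alg{B}$.
\item[{\rm (b)}] If $\alg{B}\in\R$, then $y$ is good.
\item[{\rm (c)}] If the good points of $\alg{B}$ separate its elements, then $\alg{B}\in\R$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (a) is clear. For (b), embed $\alg{B}$ into a finite power of $\alg{C}$. By Lemma~\ref{l:support}, $y$ factors through the projection of $\alg{B}$ onto fewer than $c$ coordinates. For (c), the liftings of the good points embed $\alg{B}$ into a product of members of $\R$.
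\end{proof}

\subsection{Obstructions}

Let $\alg{G}\in\V$ be finite, let $y,z,z'$ be points of $\alg{G}$ where $z$ and $z'$ have the same codomain, and let $\pi\colon\alg{E}\to\alg{K}$ be a cover with the same codomain as $y$. We call $(\alg{G},y,z,z',\pi)$ a \emph{gadget} if
\begin{itemize}
\item[(G1)] $G_0=\{g\in G\mid z(g)=z'(g)\}$ is non-empty, and the restriction of $y$ to the subalgebra $\alg{G}_0$ lifts along $\pi$;
\item[(G2)] $\im y\subseteq\im\pi$, and the subalgebra $\alg{G}^+$ of $\alg{G}\times\alg{E}$ with universe $\{(g,e)\mid y(g)=\pi(e)\}$ belongs to $\R$.
\end{itemize}
For $n\ge2$, let $\alg{G}[n]$ be the subalgebra of $\alg{G}^{\binom n2}$ consisting of the families $(g_{ij})_{1\le i<j\le n}$ for which there exist $a,a_1,\dots,a_n$ such that
\[
y(g_{ij})=a,\qquad z(g_{ij})=a_i,\qquad z'(g_{ij})=a_j\qquad\text{for all }i<j.
\]
It is non-empty by (G1). The elements $a,a_1,\dots,a_n$ are determined by the family, and so define points of $\alg{G}[n]$, which we denote by $y,z_1,\dots,z_n$.

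\begin{lemma}\label{l:pigeon}
For any gadget, if $n>c^l$, then $\alg{G}[n]\in\R^{(l)}$.
\end{lemma}
\begin{proof}
Let $\alg{B}\le\alg{G}[n]$ be $l$-generated. For some $p<q$, the points $z_p$ and $z_q$ agree on the generators, and hence on $\alg{B}$. So $g_{pq}\in G_0$ for each $g\in B$. If $h\colon\alg{G}_0\to\alg{E}$ is a lifting as in (G1), then $g\mapsto((g_{ij},h(g_{pq})))_{i<j}$ embeds $\alg{B}$ into a power of $\alg{G}^+\in\R$.
\end{proof}

A gadget is an \emph{obstruction} if $y$ is a bad point of $\alg{G}[m]$. We show next that this single test determines the behaviour of all the algebras $\alg{G}[n]$.

A sequence of points of an algebra will be regarded as one homomorphism into the product of their codomains. Let $\bar u$ be a triple of points of $\alg{B}$ and $\bar v$ a triple of points of $\alg{G}$ with the same codomains. We write $\bar u\sqsubseteq\bar v$ if, for each possibly empty sequence $w$ of fewer than $s$ points of $\alg{G}$, there is a sequence $w'$ of points of $\alg{B}$ with the same codomains such that $\im(\bar u,w')\subseteq\im(\bar v,w)$.

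\begin{lemma}\label{l:stretch}
The following are equivalent for any gadget $(\alg{G},y,z,z',\pi)$:
\begin{itemize}
\item[{\rm (i)}] $y$ is a bad point of $\alg{G}[n]$ for every $n\ge2$.
\item[{\rm (ii)}] The gadget is an obstruction.
\item[{\rm (iii)}] Some finite $\alg{B}\in\V$ has a bad point $x$ and points $u_1,\dots,u_m$ such that $(x,u_i,u_j)\sqsubseteq(y,z,z')$ for all $i<j$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) $\Rightarrow$ (ii). Immediate.

(ii) $\Rightarrow$ (iii). Take $\alg{B}=\alg{G}[m]$, $x=y$, and $u_i=z_i$, and for the pair $i<j$ take $w'=w\circ\pr_{ij}$.

(iii) $\Rightarrow$ (i). Suppose that the point $y$ of $\alg{G}[n]$ has a lifting $h$ along some cover. The points of $\alg{G}$, composed with the projections $\pr_{ij}$, separate the elements of $\alg{G}[n]$. By Lemma~\ref{l:support}, there is a sequence $\omega$ of fewer than $s$ of these compositions with $\ker\omega\subseteq\ker h$. Hence the first projection is a good point of the algebra $\alg{D}=\im(y,\omega)$. We construct a sequence $\omega'$ of points of $\alg{B}$ with $\im(x,\omega')\subseteq D$. By Lemma~\ref{l:good}(a), $x$ is then good, a contradiction.

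We may write $\omega$ as a concatenation of sequences $w_{ij}\circ\pr_{ij}$, where $(i,j)$ ranges over a set $J$ of fewer than $s$ pairs. Let $I$ be the set of indices occurring in $J$, so $|I|\le2s$. If $i$ is the $v$th smallest element of $I$, put $i'=(c+2)v$. For each $(i,j)\in J$, use (iii) to choose $w'_{ij}$ such that
\begin{equation}\label{e:dom}
\im(x,u_{i'},u_{j'},w'_{ij})\subseteq\im(y,z,z',w_{ij}),
\end{equation}
and let $\omega'$ be the concatenation of the sequences $w'_{ij}$.

Now fix $b\in B$. For $0\le v\le|I|$, there are $c+1$ indices strictly between $(c+2)v$ and $(c+2)(v+1)$, all less than $m$. The common codomain of $u_1,\dots,u_m$ has at most $c$ elements, so two of these indices, say $p<q$, satisfy $u_p(b)=u_q(b)$. Call this value $d_v$. For $1\le i\le n$, define
\[
a_i=\begin{cases}
u_{i'}(b)&\text{if }i\in I\\
d_v&\text{if $i\notin I$ and exactly $v$ elements of $I$ are less than $i$.}
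\end{cases}
\]
For all $i<j$, there are $p<q\le m$ with $(a_i,a_j)=(u_p(b),u_q(b))$. When $i$ and $j$ fall under the second case with the same $v$, this holds because $d_v$ is attained twice. So by (iii), applied to the empty sequence, we can choose $g_{ij}\in G$ such that $(y,z,z')(g_{ij})=(x(b),a_i,a_j)$. For $(i,j)\in J$, by~\eqref{e:dom}, we can require also that $w_{ij}(g_{ij})=w'_{ij}(b)$. Then $g=(g_{ij})$ belongs to $\alg{G}[n]$, and $(x,\omega')(b)=(y,\omega)(g)\in D$.
\end{proof}

The following lemma provides the key step.

\begin{lemma}\label{l:criterion}
A number $k$ can be computed from $\alg{C}$ such that the following are equivalent for any quasivariety $\Q$ with $\R\subseteq\Q\subseteq\V$:
\begin{itemize}
\item[{\rm (i)}] $\R$ is finitely axiomatizable relative to $\Q$.
\item[{\rm (ii)}] There is no obstruction $(\alg{G},y,z,z',\pi)$ with $\alg{G}\in\Q$.
\item[{\rm (iii)}] Every finite member of $\Q\cap\R^{(k)}$ is in $\R$.
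\end{itemize}
\end{lemma}
\begin{proof}
Define the \emph{profile} of a triple $\bar u$ of points of an algebra to be the set of all images $\im(\bar u,w)$, each recorded together with its list of codomains, where $w$ is a sequence of fewer than $s$ points. Each such image is a subset of a product of at most $s+2$ members of $\K$. So we can compute a bound $\kappa$ on the number of pairs consisting of a cover and a profile. By Ramsey's theorem, we can compute $r$ such that every colouring of the two-element subsets of an $r$-element set with $\kappa$ colours has a monochromatic subset of size $m$. Let $k=c^{\,r|\K|}$.

(iii) $\Rightarrow$ (i). By Lemma~\ref{l:local}.

(i) $\Rightarrow$ (ii). Suppose that there is an obstruction with $\alg{G}\in\Q$. For each $l$ and $n>c^l$, we have $\alg{G}[n]\in\Q\cap\R^{(l)}$ by Lemma~\ref{l:pigeon}, and $\alg{G}[n]\notin\R$ by Lemmas~\ref{l:stretch} and~\ref{l:good}(b). So (i) fails by Lemma~\ref{l:local}.

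(ii) $\Rightarrow$ (iii). Suppose that (iii) fails. Consider the pairs consisting of a finite algebra $\alg{B}\in(\Q\cap\R^{(k)})\setminus\R$ and a finite family $(y_t)_{t\in T}$ of points separating its elements. Choose such a pair for which the number of $t$ with $y_t$ bad is least and, subject to this, $|B|$ is least. By Lemma~\ref{l:good}(c), the family has a bad member $y$. The restriction of $y$ to any proper subalgebra is good. Otherwise, that subalgebra would not be in $\R$, and together with the restricted family it would contradict our choice.

Since $\alg{B}\in\R^{(k)}\setminus\R$, we have $|B|>k$. The points of $\alg{B}$ separate its elements, so there are more than $r|\K|$ of them, and there are distinct points $u_1,\dots,u_r$ with a common codomain. For $i<j$, the set $B_{ij}=\{b\mid u_i(b)=u_j(b)\}$ is empty or a proper subalgebra. Choose a cover along which the restriction of $y$ to $B_{ij}$ lifts, taking any cover with the codomain of $y$ if $B_{ij}=\emptyset$. Colour $\{i,j\}$ with this cover and the profile of $(y,u_i,u_j)$. After passing to a subsequence, all pairs among $u_1,\dots,u_m$ have the same profile and the same cover $\pi\colon\alg{E}\to\alg{K}$.

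We claim that $(\alg{B},y,u_1,u_2,\pi)$ is a gadget. As $m>c$, each $b\in B$ lies in $B_{ij}$ for some $i<j\le m$. Hence $\im y\subseteq\im\pi$. Also $B_{12}\ne\emptyset$, because $\im(y,u_1,u_2)=\im(y,u_i,u_j)$. It remains to show that $\alg{B}^+\in\R$. This algebra is a subalgebra of $\alg{B}\times\alg{E}$, so it belongs to $\Q\cap\R^{(k)}$. Its elements are separated by the points $y_t\circ\pr_1$ together with the coordinate maps $\alg{E}\to\alg{C}$ composed with $\pr_2$. By Lemma~\ref{l:good}, the latter points are good, and $y_t\circ\pr_1$ is good whenever $y_t$ is. In addition, $y\circ\pr_1=\pi\circ\pr_2$ is good. This family therefore has fewer bad members than $(y_t)_{t\in T}$, and minimality gives $\alg{B}^+\in\R$.

Finally, equality of profiles gives $(y,u_i,u_j)\sqsubseteq(y,u_1,u_2)$ for all $i<j\le m$. So the gadget is an obstruction by Lemma~\ref{l:stretch}, and (ii) fails.
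\end{proof}

When $\Q=\V$, we may also take quotients, and this bounds the search for an obstruction.

\begin{lemma}\label{l:small}
If there is an obstruction, then there is one whose algebra has at most $s^{s+3}$ elements.
\end{lemma}
\begin{proof}
Let $(\alg{G},y,z,z',\pi)$ be an obstruction and $h\colon\alg{G}_0\to\alg{E}$ a lifting as in (G1). By Lemma~\ref{l:support}, applied to $\alg{G}_0$, there is a sequence $w$ of fewer than $s$ points of $\alg{G}$ with $G_0^2\cap\ker w\subseteq\ker h$. Let $\theta=\ker(y,z,z',w)$.

Let $\alpha$ and $\beta$ be the kernels of $\pr_1\colon\alg{G}^+\to\alg{G}$ and $\pr_2\colon\alg{G}^+\to\alg{E}$, and note that $\pr_1$ is onto by (G2). Since $\alg{G}^+\in\R$, each of the at most $s+2$ points in $(y,z,z',w)$, composed with $\pr_1$, has a lifting along a cover. Let $\psi$ be the intersection of $\beta$ with the kernels of these liftings. Then $\alg{G}^+/\psi$ belongs to $\R$ and has at most $s^{s+3}$ elements. The congruence $\psi\vee\alpha$ is the preimage under $\pr_1$ of a congruence $\varphi$ of $\alg{G}$, and $\alg{H}=\alg{G}/\varphi$ also has at most $s^{s+3}$ elements. Both $\psi$ and $\alpha$ are contained in the preimage of $\theta$, so $\varphi\subseteq\theta$, and $y,z,z'$ induce points of $\alg{H}$.

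We check that these points and $\pi$ form a gadget. The algebra $\alg{H}_0$ is the image of $\alg{G}_0$, and $h$ induces a lifting on it by the choice of $w$. So (G1) holds. The map $(g,e)\mapsto(g/\varphi,e)$ takes $\alg{G}^+$ onto $\alg{H}^+$, and its kernel is
\[
(\psi\vee\alpha)\cap\beta=(\psi\cap\beta)\vee(\alpha\cap\beta)=\psi.
\]
So $\alg{H}^+\in\R$ and (G2) holds. Finally, the quotient map induces a homomorphism $\alg{G}[m]\to\alg{H}[m]$ commuting with $y$. By Lemma~\ref{l:good}(a), $y$ is a bad point of $\alg{H}[m]$.
\end{proof}

\subsection{Valid and Admissible Quasi-identities}

We can now prove the positive results. Both are obvious for trivial algebras.

\begin{theorem}\label{t:qbasis}
There is an algorithm that, given a finite algebra $\alg{C}$ generating a congruence-distributive variety, decides whether $\Qg(\alg{C})$ is finitely axiomatizable. In particular, it is decidable whether a finite lattice has a finite basis of quasi-identities.
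\end{theorem}
\begin{proof}
By Baker's theorem, $\R$ is finitely axiomatizable iff it is finitely axiomatizable relative to $\V$. By Lemmas~\ref{l:criterion} and~\ref{l:small}, this holds iff there is no obstruction with at most $s^{s+3}$ elements. Up to isomorphism there are finitely many candidates. Each can be tested by listing homomorphisms between finite algebras, since a finite algebra is in $\V$ or $\R$ iff its elements are separated by homomorphisms to members of $\K$ or to $\alg{C}$, respectively.
\end{proof}

\begin{theorem}\label{t:adm}
Given a finite algebra $\alg{A}$ generating a congruence-distributive variety, a finite set $\Lambda$ of quasi-identities can be computed such that:
\begin{itemize}
\item[{\rm (a)}] For every quasivariety $\Q$ with $\Vg(\Q)=\Vg(\alg{A})$, and in particular for $\Q=\Qg(\alg{A})$, if the admissible quasi-identities of $\Q$ have a finite basis, then $\Lambda$ is such a basis.
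\item[{\rm (b)}] It is decidable from $\alg{A}$ whether the admissible quasi-identities of $\Vg(\alg{A})$ have a finite basis, and the answer is the same for every finitely axiomatizable $\Q$ as in {\rm (a)}.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\alg{C}=\F(|A|)$. Then $\V=\Vg(\alg{A})$ and, by Lemma~\ref{l:free}, $\R=\Qg(\F_\Q)\subseteq\Q$. Let $\Lambda=\Lambda_k(\R)$, with $k$ as in Lemma~\ref{l:criterion}. This set is computed by testing finitely many quasi-identities in $\alg{C}$. Part (a) follows from Lemmas~\ref{l:criterion} and~\ref{l:local}. If $\Q$ is finitely axiomatizable, as $\Vg(\alg{A})$ is, then $\R$ is finitely axiomatizable relative to $\Q$ iff it is finitely axiomatizable. So (b) follows from Theorem~\ref{t:qbasis}.
\end{proof}

Whether (b) applies to $\Qg(\alg{A})$ is itself decidable by Theorem~\ref{t:qbasis}. The bounds obtained here are far too large for practical use, so short bases such as those of~\cite{CM15} still require an analysis of the individual case.

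\section{Arbitrary Finite Algebras}\label{s:general}

In this section, we construct from a machine $M$ two finite algebras $\alg{A}$ and $\alg{C}$ that generate the same variety, and prove the following:
\begin{itemize}
\item $\Qg(\alg{A})$ is always finitely axiomatizable (Lemma~\ref{l:axioms}).
\item $\Qg(\alg{C})$ is finitely axiomatizable iff $M$ accepts all but finitely many inputs (Lemma~\ref{l:dichotomy}).
\item After an expansion that preserves these properties, the free algebra generates, as a universal class, exactly the non-trivial members of $\Qg(\alg{C})$ (Lemma~\ref{l:switch}).
\end{itemize}
The axioms of $\Qg(\alg{C})$ will say that a path in a certain directed graph can be closed by an arc, provided that a label for this arc exists. A long path can be treated in short steps only if labels for shortcuts are available, and these are produced by accepting runs of $M$.

\subsection{Machines}

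A \emph{machine} $M$ is a non-deterministic one-tape Turing machine with a blank symbol $\Box$ and distinct states $q_0$ and $q_f$. An instruction $(q,\sigma,q',\sigma',\delta)$ replaces the state $q$ and scanned symbol $\sigma$ by $q'$ and $\sigma'$, and moves the head in direction $\delta$, left or right. We say that $M$ \emph{accepts} $n$ if, started in state $q_0$ on the first of $n$ blank cells, it has a run within these cells that reaches state $q_f$ with the head on the $n$th cell. We call $M$ \emph{cofinite} if it accepts all but finitely many $n$.

The set of cofinite machines is $\Sigma^0_2$-hard. Indeed, the set of $e$ for which the $e$th computably enumerable set $W_e$ is finite is $\Sigma^0_2$-complete~\cite[Chapter~IV]{Soa87}. Let $T_e$ be a deterministic machine that runs forever on a one-way infinite tape and enters a signal state once for each element of $W_e$. Let $M_e$ guess and mark the last of its $n$ cells and simulate $n-1$ steps of $T_e$, counting on a second track. Unless $T_e$ is then in the signal state, $M_e$ enters $q_f$ on the marked cell. Clearly $M_e$ is cofinite iff $W_e$ is finite.

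Fix a machine $M$. We code its configurations in powers of a finite algebra $\alg{S}$, adapting a technique of McKenzie~\cite{McK96a}. The elements of $\alg{S}$ are:
\begin{itemize}
\item an error element $\bot$;
\item the three \emph{links} $[b,b']$, where $b\le b'$ in $\{0,1\}$;
\item the tuples $(q;b_0,b_1,b_2,b_3;\gamma)$, where $q$ is a state, $\gamma$ is a symbol, and $b_0\le b_1\le b_2\le b_3$ in $\{0,1\}$.
\end{itemize}
Every element is a constant. The remaining operations, where $\iota=(q,\sigma,q',\sigma',\delta)$ ranges over the instructions, are
\begin{align*}
\start([b_0,b_2],[b_0,b_3])&=(q_0;b_0,b_0,b_2,b_3;\Box)\\
\step_\iota((q;b_0,b_1,b_2,b_3;\gamma),[b_2,b])&=(q';b_0,b_2,b,b_3;\gamma')&&\text{if $\delta$ is right}\\
\step_\iota((q;b_0,b_1,b_2,b_3;\gamma),[b,b_1])&=(q';b_0,b,b_1,b_3;\gamma')&&\text{if $\delta$ is left}\\
\out((q_f;b_0,b_1,b_2,b_2;\gamma))&=[b_0,b_1].
\end{align*}
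For $\step_\iota$ we require that either $b_1=b_2$ and $\gamma'=\gamma$, or $b_1<b_2$, $\gamma=\sigma$, and $\gamma'=\sigma'$. An operation takes the value $\bot$ if its arguments do not have the required form or if the displayed value is not an element of $\alg{S}$.

For a non-empty set $X$ and $a\le a'$ in $\{0,1\}^X$, let $[a,a']\in S^X$ be defined coordinatewise. For a chain $\bar a=(a_0\le\dots\le a_n)$ in $\{0,1\}^X$, let $\alg{S}(\bar a)$ be the subalgebra of $\alg{S}^X$ generated by
\[
[a_0,a_1],\ [a_1,a_2],\ \dots,\ [a_{n-1},a_n],\ \text{ and }\ [a_0,a_n].
\]

\begin{lemma}\label{l:machine}
Let $n\ge3$.
\begin{itemize}
\item[{\rm (a)}] If $M$ accepts $n$, then $[a_0,a_{n-1}]\in\alg{S}(\bar a)$.
\item[{\rm (b)}] If $M$ does not accept $n$ and $0<a_0<\dots<a_n<1$, then the generators are the only non-constant vectors of links in $\alg{S}(\bar a)$.
\end{itemize}
\end{lemma}
\begin{proof}
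The sets $X_j=\{p\in X\mid a_{j-1}(p)<a_j(p)\}$, for $1\le j\le n$, are disjoint. The \emph{code} of a configuration with state $q$, head position $i$, and tape $\gamma_1\dots\gamma_n$ is the vector whose entry at $p$ is $(q;a_0(p),a_{i-1}(p),a_i(p),a_n(p);\gamma)$, where $\gamma=\gamma_j$ if $p\in X_j$, and $\gamma=\Box$ if $p$ lies in no $X_j$.

(a) The initial configuration has code $\start([a_0,a_1],[a_0,a_n])$. If an instruction $\iota$ is executed at position $i$, then the new code is obtained by applying $\step_\iota$ to the old code and $[a_i,a_{i+1}]$ or $[a_{i-2},a_{i-1}]$, according to the direction. Applying $\out$ to the code of an accepting configuration gives $[a_0,a_{n-1}]$.

(b) It suffices to show that the vectors of the following five kinds form a subalgebra:
\begin{enumerate}
\item vectors with an entry $\bot$;
\item constant vectors;
\item the generators;
\item codes of reachable configurations;
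\item the vectors $\start(v,v)$, where $v$ is a generator.
\end{enumerate}
Suppose that an operation applied to such vectors gives a vector with no entry $\bot$. Then no argument is of kind (1). In kinds (3)--(5), each $\{0,1\}$-valued component is one of the non-constant vectors $a_j$. Each binary operation requires its arguments to share such a component. So either all arguments are constant, and so is the result, or all are of kinds (3)--(5). Assume the latter.

For $\start$, the arguments are generators $[a,a']$ and $[a,a'']$ with $a'\le a''$. So they are equal, or they are $[a_0,a_1]$ and $[a_0,a_n]$, and the result is of kind (5) or (4).

For $\step_\iota$, a first argument $\start([a,a'],[a,a'])$ would require the second argument to be $[a',a']$ or $[a,a]$, neither of which is a generator. So the first argument is a code, with head position $i$, say. The second is a generator beginning with $a_i$ or ending with $a_{i-1}$, according to the direction. As $1\le i\le n$, it is $[a_i,a_{i+1}]$ with $i<n$, or $[a_{i-2},a_{i-1}]$ with $i>1$. Since $X_i\ne\emptyset$, the scanned symbol is $\sigma$. Hence $\iota$ can be executed and the result is the code of the next configuration.

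For $\out$, the argument would have state $q_f\neq q_0$, so it would be a code, with head position $i$ satisfying $a_i=a_n$. This is impossible because $M$ does not accept $n$.
\end{proof}

\subsection{Two Many-Sorted Algebras}

It is convenient to use algebras with finitely many sorts, all non-empty. These are converted to ordinary algebras by a standard construction (see~\cite{Bar72,MRS13}). The universe is the product of the sorts. One operation assembles an element from the $i$th component of its $i$th argument, for each $i$. Each many-sorted operation $o$ becomes an operation that applies $o$ to the appropriate components of $x_1,\dots,x_r$ and substitutes the result for the appropriate component of an extra argument $x_0$.

Up to isomorphism, the algebras so obtained form a finitely based variety. The construction is an equivalence of categories that preserves products, embeddings, and surjections, and takes free algebras with countably infinitely many generators of each sort to free algebras of countably infinite rank. Identities translate in both directions into finite sets of identities, so finite axiomatizability is preserved and reflected. We may therefore work with many-sorted algebras throughout.

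Let $L=\{0,1\}^2$ with the product order, regarded as a reflexive directed graph, and write $u=(u_1,u_2)$ for $u\in L$. Let $\Omega$ be the set of order-preserving maps $L\to L$ that preserve first coordinates. For a finite non-empty reflexive directed graph $H$, define an algebra $\alg{D}(H)$ with five sorts:
\begin{itemize}
\item $\srt{P}$ is the Boolean algebra $\{0,1\}$.
\item $\srt{S}$ is the algebra $\alg{S}$, with the characteristic function $\chi_t\colon\srt{S}\to\srt{P}$ of $\{t\}$ for each $t\in S$.
\item $\srt{N}=\{0,1\}\times H$, with the first projection $\tau\colon\srt{N}\to\srt{P}$.
\item $\srt{Z}$ is the set of arc-preserving maps $L\to H$, with operations $\nu_u\colon\srt{Z}\to\srt{N}$ for $u\in L$ and $\rho_e\colon\srt{Z}\to\srt{Z}$ for $e\in\Omega$, given by $\nu_u(z)=(u_1,z(u))$ and $\rho_e(z)=z\circ e$.
\item $\srt{W}$ consists of two copies of $\srt{S}\times\srt{N}\times\srt{N}$, glued along the triples $([b,b'],(b,h),(b',h'))$ such that $h\to h'$ in $H$. The two inclusions are operations $f,g\colon\srt{S}\times\srt{N}\times\srt{N}\to\srt{W}$.
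\end{itemize}
Let $H_0$ be the chain $0\le1$, and let $H_1$ be the graph on $\{0,1,2\}$ with all arcs except $1\to0$. We set
\[
\alg{C}=\alg{D}(H_0),\qquad\alg{A}=\alg{D}(H_1).
\]

Write $R(v,x,y)$ for the identity $f(v,x,y)\eq g(v,x,y)$, and $\Lk(v,x,y)$ for the three identities
\[
\chi_{[0,0]}(v)\eq\neg\tau(y),\qquad\chi_{[0,1]}(v)\eq\neg\tau(x)\wedge\tau(y),\qquad\chi_{[1,1]}(v)\eq\tau(x),
\]
which say in $\alg{D}(H)$ that $\tau(x)\le\tau(y)$ and $v=[\tau(x),\tau(y)]$. Let $\Gamma$ be a finite set of quasi-identities expressing the following conditions, all of which hold in every $\alg{D}(H)$:
\begin{itemize}
\item[(A1)] $\srt{P}$ is a Boolean algebra, and $0\eq1\imp x\eq y$ in each sort.
\item[(A2)] The elements $\chi_t(v)$ are pairwise disjoint, have join $1$, and jointly determine $v$. For each operation $o$ of $\alg{S}$, including the constants,
\[
\chi_t(o(v_1,\dots,v_r))\eq\bigvee\{\chi_{t_1}(v_1)\wedge\dots\wedge\chi_{t_r}(v_r)\mid o(t_1,\dots,t_r)=t\}.
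\]
\item[(A3)] The elements $\nu_u(z)$ jointly determine $z$. Also $\tau(\nu_u(z))\eq u_1$ and $\nu_u(\rho_e(z))\eq\nu_{e(u)}(z)$, and $R([u_1,u'_1],\nu_u(z),\nu_{u'}(z))$ holds for $u\le u'$.
\item[(A4)] $f$ and $g$ are one-to-one, and $f(v,x,y)\eq g(v',x',y')$ implies $v\eq v'$, $x\eq x'$, and $y\eq y'$.
\item[(A5)] $R(v,x,y)$ implies $\Lk(v,x,y)$, and $\Lk(v,x,x)$ implies $R(v,x,x)$.
\end{itemize}
Consider also the following quasi-identities, where $n\ge2$. They hold in $\alg{D}(H)$ whenever $H$ is a poset.
\begin{align}
R(v,x,y),\ R(v,y,x)&\quad\imp\quad x\eq y\tag{$\mathrm{T}_1$}\\
R(v_1,x_0,x_1),\ \dots,\ R(v_n,x_{n-1},x_n),\ \Lk(v,x_0,x_n)&\quad\imp\quad R(v,x_0,x_n).\tag{$\mathrm{T}_n$}
\end{align}

Let $\alg{B}$ be a non-trivial model of $\Gamma$, and let $X$ be the non-empty set of Boolean homomorphisms $\srt{P}^{\alg{B}}\to\{0,1\}$. By (A1) and (A2), we may regard $\srt{P}^{\alg{B}}$ as a subalgebra of $\{0,1\}^X$ and $\srt{S}^{\alg{B}}$ as a subalgebra of $\alg{S}^X$, with each $\chi_t$ acting coordinatewise. Make $\srt{N}^{\alg{B}}$ a directed graph by putting $x\to y$ if $R(v,x,y)$ holds for some $v$. By (A5), this $v$ must be $[\tau(x),\tau(y)]$.

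Each $p\in X$ and arc-preserving map $h\colon\srt{N}^{\alg{B}}\to H$ give rise to a homomorphism $\alg{B}\to\alg{D}(H)$. On $\srt{P}$ and $\srt{S}$ it is evaluation at $p$, and on $\srt{N}$ and $\srt{Z}$ it is
\begin{equation}\label{e:hom}
x\mapsto(\tau(x)(p),h(x)),\qquad z\mapsto(u\mapsto h(\nu_u(z))).
\end{equation}
By (A3), these maps are well defined and preserve $\tau$, $\nu_u$, and $\rho_e$. They also preserve $R$, so by (A4) they extend consistently to the values of $f$ and $g$. The other elements of $\srt{W}^{\alg{B}}$ can be sent anywhere.

\begin{lemma}\label{l:axioms}
$\Gamma$ axiomatizes $\Qg(\alg{A})$, and $\Gamma\cup\{\mathrm{T}_n\mid n\ge1\}$ axiomatizes $\Qg(\alg{C})$.
\end{lemma}
\begin{proof}
Let $\alg{B}$ be a non-trivial model of the axioms in question. We show that the homomorphisms just described separate its elements. Taking $h$ constant, they separate elements of sort $\srt{P}$ or $\srt{S}$, and elements of sort $\srt{N}$ with different values under $\tau$. Elements of sort $\srt{Z}$ are separated once those of sort $\srt{N}$ are. The same is true for elements of sort $\srt{W}$, apart from pairs $f(v,x,y)\ne g(v,x,y)$. If $\Lk(v,x,y)$ fails, it fails at some $p\in X$, and such a pair is separated too. It therefore suffices to find an arc-preserving map $h$ for each of the following tasks:
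\begin{itemize}
\item[(a)] Given $x\ne y$ with $\tau(x)=\tau(y)$, ensure that $h(x)\ne h(y)$.
\item[(b)] Given $\Lk(v,x,y)$ and $x\not\to y$, ensure that $h(x)=1$ and $h(y)=0$.
\end{itemize}
Note that $x\ne y$ in (b), by (A5).

For $H_1$, in (a) send $x$ to $0$ and everything else to $2$. In (b), send $x$ to $1$, $y$ to $0$, and everything else to $2$.

For $H_0$, let $h_x$ be the characteristic function of the set of elements reachable from $x$, including $x$. In (b), the axioms $\mathrm{T}_n$ show that $y$ is not reachable from $x$, so $h_x$ works. In (a), if neither $h_x$ nor $h_y$ works, then $x$ and $y$ lie on a closed directed walk. Along this walk $\tau$ is constant, so $v=[\tau(x),\tau(x)]$ belongs to $\srt{S}^{\alg{B}}$. The axioms $\mathrm{T}_n$ give $R(v,x,y)$ and $R(v,y,x)$, and $\mathrm{T}_1$ gives $x=y$, a contradiction.
\end{proof}

\begin{lemma}\label{l:dichotomy}
The following are equivalent:
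\begin{itemize}
\item[{\rm (i)}] $M$ is cofinite.
\item[{\rm (ii)}] $\Qg(\alg{C})$ is finitely axiomatizable.
\end{itemize}
\end{lemma}
\begin{proof}
(i) $\Rightarrow$ (ii). By Lemma~\ref{l:axioms}, it suffices to derive $\mathrm{T}_n$ from $\Gamma$, $\mathrm{T}_{n-1}$, and $\mathrm{T}_2$ whenever $M$ accepts $n\ge3$. Suppose that the premises of $\mathrm{T}_n$ hold in a non-trivial model $\alg{B}$ of these axioms, and let $a_i=\tau(x_i)$. Then $v_1,\dots,v_n,v$ are the generators of $\alg{S}(\bar a)$. By Lemma~\ref{l:machine}(a), $[a_0,a_{n-1}]\in\srt{S}^{\alg{B}}$. So $\mathrm{T}_{n-1}$ gives $x_0\to x_{n-1}$, and $\mathrm{T}_2$ gives $R(v,x_0,x_n)$.

(ii) $\Rightarrow$ (i). By compactness, $\Qg(\alg{C})$ is axiomatized by $\Gamma$ and finitely many of the $\mathrm{T}_j$. So it suffices to construct, whenever $M$ does not accept $n\ge3$, a model of $\Gamma$ that satisfies $\mathrm{T}_j$ exactly when $j\ne n$.

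Let $X=\{0,\dots,n+1\}$ and let $a_i$ be the characteristic function of $\{0,\dots,i\}$. Take $\srt{P}=\{0,1\}^X$ and $\srt{S}=\alg{S}(\bar a)$, identifying the elements of $\alg{C}$ of these sorts with constant vectors. Take $\srt{Z}$, $\nu_u$, and $\rho_e$ as in $\alg{C}$, and obtain $\srt{N}$ from $\srt{N}^{\alg{C}}$ by adding elements $x_0,\dots,x_n$ with $\tau(x_i)=a_i$. Form $\srt{W}$ by gluing two copies of $\srt{S}\times\srt{N}\times\srt{N}$ along the triples that satisfy $R$ in $\alg{C}$ and the triples $([a_{i-1},a_i],x_{i-1},x_i)$.

The graph on $\srt{N}$ is the disjoint union of the graph of $\alg{C}$ and the path $x_0\to\dots\to x_n$. By Lemma~\ref{l:machine}(b), $\Lk(v,x_i,x_j)$ holds for some $v$ only if $j=i+1$ or $(i,j)=(0,n)$. Hence $\Gamma$ holds, as does $\mathrm{T}_j$ for each $j\ne n$. But $\mathrm{T}_n$ fails, since $x_0\not\to x_n$.
\end{proof}

\subsection{Admissible Clauses and Quasi-identities}

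To treat clauses together with quasi-identities, we arrange that the free algebra contains all finite powers of $\alg{C}$. For an algebra $\alg{B}$ of the language above, let $\alg{B}^*$ be obtained by adding the Boolean algebra $\{0,1\}$ as a new sort $\srt{E}$ and, for each old sort, an operation $\sw$ with first argument of sort $\srt{E}$, defined by $\sw(1,x,y)=x$ and $\sw(0,x,y)=y$. This is a variant of a product introduced by McKenzie~\cite{McK84}.

Homomorphisms extend to the expansions. Moreover, for $\alg{D}\in\{\alg{A},\alg{C}\}$ and non-trivial $\alg{B}$,
\begin{equation}\label{e:star}
\alg{B}\in\Qg(\alg{D})\qquad\text{iff}\qquad\alg{B}^*\in\Qg(\alg{D}^*).
\end{equation}
From left to right, extend an embedding into a non-empty power of $\alg{D}$ diagonally to $\srt{E}$. From right to left, take reducts.

\begin{lemma}\label{l:switch}
Let $\F^*$ be the free algebra of $\Qg(\alg{A}^*)$ with countably infinitely many generators of each sort.
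\begin{itemize}
\item[{\rm (a)}] For $\alg{D}\in\{\alg{A},\alg{C}\}$, $\Qg(\alg{D}^*)$ is finitely axiomatizable iff $\Qg(\alg{D})$ is.
\item[{\rm (b)}] $\Qg(\F^*)=\Qg(\alg{C}^*)$, and $\Ug(\F^*)$ consists of the non-trivial members of $\Qg(\alg{C}^*)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Suppose that $\Qg(\alg{D}^*)$ is finitely axiomatizable. Substituting $0$ and $1$ for the variables of sort $\srt{E}$ in all possible ways turns its axioms into a first-order sentence of the old language. By~\eqref{e:star}, this sentence defines $\Qg(\alg{D})$ among non-trivial algebras. So $\Qg(\alg{D})$ is finitely axiomatizable, by compactness.

Conversely, let $\Lambda$ be a finite set of quasi-identities axiomatizing $\Qg(\alg{D})$. Write $x\equiv_e y$ for $\sw(e,x,y)\eq y$, which says in $\alg{D}^*$ that $e=1$ implies $x=y$. The following conditions are expressed by finitely many quasi-identities valid in $\alg{D}^*$:
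\begin{itemize}
\item $\srt{E}$ is a Boolean algebra, and each $\equiv_e$ is a congruence for the old operations.
\item $\equiv_0$ is the full relation, $\equiv_1$ is equality, and $\equiv_{e\vee e'}$ is the intersection of $\equiv_e$ and $\equiv_{e'}$.
\item $\sw(e,x,y)\equiv_e x$ and $\sw(e,x,y)\equiv_{\neg e}y$.
\item If $0\equiv_e1$ in sort $\srt{P}$, then $e\eq0$.
\item The members of $\Lambda$ hold with $\equiv_e$ in place of $\eq$.
\end{itemize}
Let $\alg{B}$ satisfy these conditions and let $U$ be an ultrafilter of $\srt{E}^{\alg{B}}$. The directed union of the relations $\equiv_e$, for $e\in U$, is a congruence for the old operations. The quotient $\alg{B}_U$ is non-trivial and satisfies $\Lambda$, so $\alg{B}_U^*\in\Qg(\alg{D}^*)$ by~\eqref{e:star}. The quotient map and the characteristic function of $U$ form a homomorphism $\alg{B}\to\alg{B}_U^*$. These homomorphisms separate the elements of sort $\srt{E}$. They also separate any $x\ne y$ of an old sort, because $\{e\mid x\equiv_e y\}$ is a proper ideal and is therefore disjoint from some ultrafilter. Hence $\alg{B}\in\Qg(\alg{D}^*)$.

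(b) We first show that $\Vg(\alg{A}^*)=\Vg(\alg{C}^*)$. Let $H$ be the disjoint union of copies of $L$, one for each arc-preserving map $L\to H_1$. These maps combine to an arc-preserving map $H\to H_1$, which induces a homomorphism from $\alg{D}(H)$ onto $\alg{A}$. As $H$ is a poset, Lemma~\ref{l:axioms} gives $\alg{D}(H)\in\Qg(\alg{C})$. It also gives $\alg{C}\in\Qg(\alg{A})$. The claim now follows from~\eqref{e:star}. In particular, $\F^*\in\Qg(\alg{C}^*)$.

Next, $\alg{C}$ is generated by the second projection $z_0\colon L\to H_0$, an element of sort $\srt{Z}$. The graph on $\srt{N}^{\alg{C}}$ is $L$, and $\nu_u(z_0)=u$. So for each $z\in\srt{Z}^{\alg{C}}$, taking $h=z$ in~\eqref{e:hom} gives an endomorphism of $\alg{C}$ sending $z_0$ to $z$.

For $l\ge1$, let $Y=\{0,1\}^l$. The algebra $(\alg{C}^*)^Y$ is generated by the constant vector $z_0$ and the $l$ projections $Y\to\{0,1\}$ of sort $\srt{E}$. Indeed, $z_0$ yields all constant vectors, the projections yield all of $\{0,1\}^Y$, and $\sw$ yields the rest. Any assignment of values in $\alg{C}^*$ to these generators extends to a homomorphism: evaluate at the appropriate element of $Y$ and then apply an endomorphism as above. So $(\alg{C}^*)^Y$ is free on these generators, and embeds into $\F^*$.

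Thus every non-trivial finite member of $\Qg(\alg{C}^*)$ embeds into $\F^*$. A member of $\Qg(\alg{C}^*)$ is non-trivial iff it satisfies $0\eq1\imp\emptyset$ in sort $\srt{P}$, as $\F^*$ does. Both assertions now follow by local finiteness.
\end{proof}

\begin{theorem}\label{t:undec}
For ordinary finite algebras of finite language:
\begin{itemize}
\item[{\rm (a)}] The set of algebras $\alg{A}$ such that the admissible quasi-identities of $\Qg(\alg{A})$ have a finite basis is $\Sigma^0_2$-complete, as is the corresponding set for admissible clauses. Both problems remain $\Sigma^0_2$-hard if $\Qg(\alg{A})$ is promised to be finitely axiomatizable, or if it is replaced by $\Vg(\alg{A})$.
\item[{\rm (b)}] The set of algebras whose quasi-identities have a finite basis is $\Sigma^0_2$-hard, and in particular undecidable.
\end{itemize}
\end{theorem}
\begin{proof}
The one-sorted versions of $\alg{A}^*$ and $\alg{C}^*$ are computable from $M$. By Lemmas~\ref{l:axioms}, \ref{l:dichotomy}, and~\ref{l:switch}(a), $\Qg(\alg{A}^*)$ is finitely axiomatizable, and $\Qg(\alg{C}^*)$ is finitely axiomatizable iff $M$ is cofinite. This proves (b).

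By Lemma~\ref{l:switch}(b), each of $\Qg(\F^*)$ and $\Ug(\F^*)$ is finitely axiomatizable iff $M$ is cofinite. In that case, both are finitely axiomatizable relative to $\Qg(\alg{A}^*)$ and to $\Vg(\alg{A}^*)$. Otherwise, neither is finitely axiomatizable relative to the finitely axiomatizable class $\Qg(\alg{A}^*)$, nor therefore relative to $\Vg(\alg{A}^*)$. This gives the hardness assertions in (a). The two sets belong to $\Sigma^0_2$ by Lemmas~\ref{l:local} and~\ref{l:free}.
\end{proof}

It follows that Theorem~\ref{t:adm}(a) also fails without congruence-distributivity, even for algorithms that need not always terminate.

\begin{corollary}\label{c:nosearch}
There is no algorithm that, given a finite algebra $\alg{A}$, outputs a finite basis for the admissible quasi-identities of $\Qg(\alg{A})$ whenever one exists. The same holds for admissible clauses.
\end{corollary}
\begin{proof}
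Whether a given finite set is a basis can be tested on the finite members of $\Qg(\alg{A})$, so by Lemma~\ref{l:free} this is a $\Pi^0_1$ condition. Given such an algorithm, a finite basis would exist iff the algorithm terminates and any output it produces is a basis. This is a $\Pi^0_2$ condition, contradicting $\Sigma^0_2$-completeness.
\end{proof}

Two cases are left open when $\Vg(\alg{A})$ is congruence-distributive. We do not know whether Theorem~\ref{t:adm} has an analogue for admissible clauses. Also, if neither $\Qg(\alg{A})$ nor the quasivariety generated by its free algebras is finitely axiomatizable, then Theorem~\ref{t:adm}(a) supplies the only candidate for a finite basis that needs to be considered, but we have no procedure for verifying it.

\begin{thebibliography}{99}

\bibitem{Bak77} K.~A. Baker, Finite equational bases for finite algebras in a congruence-distributive equational class, \emph{Adv. Math.} 24 (1977), 207--243.

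\bibitem{Bar72} M.~Barr, The point of the empty set, \emph{Cahiers Topologie G\'eom. Diff\'erentielle} 13 (1972), 357--368.

\bibitem{Bel78} V.~P. Belkin, Quasi-identities of finite rings and lattices, \emph{Algebra and Logic} 17 (1978), 171--179.

\bibitem{BS81} S.~Burris and H.~P. Sankappanavar, \emph{A Course in Universal Algebra}, Springer, 1981.

\bibitem{CFMP18} L.~M. Cabrer, B.~Freisberg, G.~Metcalfe, and H.~A. Priestley, Checking admissibility using natural dualities, arXiv:1801.02046.

\bibitem{CM15} L.~M. Cabrer and G.~Metcalfe, Admissibility via natural dualities, arXiv:1501.06141.

\bibitem{CP18} L.~M. Cabrer and H.~A. Priestley, Sugihara algebras: admissibility algebras via the Test Spaces Method, arXiv:1809.07816.

\bibitem{CaM24} L.~Carai and T.~Moraschini, On the universal theory of the free pseudocomplemented distributive lattice, arXiv:2409.03640.

\bibitem{DMMN09} W.~Dziobiak, M.~Mar\'oti, R.~McKenzie, and A.~Nurakunov, The weak extension property and finite axiomatizability for quasivarieties, \emph{Fund. Math.} 202 (2009), 199--223.

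\bibitem{GS79} V.~A. Gorbunov and D.~M. Smirnov, Finite algebras and the general theory of quasivarieties, in \emph{Finite Algebra and Multiple-Valued Logic (Szeged, 1979)}, Colloq. Math. Soc. J\'anos Bolyai 28, 325--332.

\bibitem{HN04} P.~Hell and J.~Ne\v{s}et\v{r}il, \emph{Graphs and Homomorphisms}, Oxford University Press, 2004.

\bibitem{Jac08} M.~Jackson, Flat algebras and the translation of universal Horn logic to equational logic, \emph{J. Symbolic Logic} 73 (2008), 90--128.

\bibitem{JMM02} J.~Je\v{z}ek, M.~Mar\'oti, and R.~McKenzie, The finite quasi-equational base problem, lecture at the Conference on Universal Algebra and Lattice Theory, Szeged, 2002.

\bibitem{Jon67} B.~J\'onsson, Algebras whose congruence lattices are distributive, \emph{Math. Scand.} 21 (1967), 110--121.

\bibitem{Lor55} P.~Lorenzen, \emph{Einf\"uhrung in die operative Logik und Mathematik}, Springer, 1955.

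\bibitem{MM04} M.~Mar\'oti and R.~McKenzie, Finite basis problems and results for quasivarieties, \emph{Studia Logica} 78 (2004), 293--320.

\bibitem{McK84} R.~McKenzie, A new product of algebras and a type reduction theorem, \emph{Algebra Universalis} 18 (1984), 29--69.

\bibitem{McK96a} R.~McKenzie, The residual bound of a finite algebra is not computable, \emph{Internat. J. Algebra Comput.} 6 (1996), 29--48.

\bibitem{McK96b} R.~McKenzie, Tarski's finite basis problem is undecidable, \emph{Internat. J. Algebra Comput.} 6 (1996), 49--104.

\bibitem{MR13} G.~Metcalfe and C.~R\"othlisberger, Admissibility in finitely generated quasivarieties, arXiv:1305.3530.

\bibitem{MRS13} A.~Mu\'cka, A.~B. Romanowska, and J.~D.~H. Smith, Many-sorted and single-sorted algebras, \emph{Algebra Universalis} 69 (2013), 171--190.

\bibitem{NO12} J.~Ne\v{s}et\v{r}il and P.~Ossona de Mendez, \emph{Sparsity: Graphs, Structures, and Algorithms}, Springer, 2012.

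\bibitem{Pig88} D.~Pigozzi, Finite basis theorems for relatively congruence-distributive quasivarieties, \emph{Trans. Amer. Math. Soc.} 310 (1988), 499--533.

\bibitem{Rim96} V.~V. Rimatskii, Bases of admissible inference rules in tabular modal logics of depth 2, \emph{Algebra i Logika} 35 (1996), 612--622.

\bibitem{Ryb95} V.~V. Rybakov, Even tabular modal logics sometimes do not have independent base for admissible rules, \emph{Bull. Sect. Logic} 24 (1995), 37--40.

\bibitem{Ryb97} V.~V. Rybakov, \emph{Admissibility of Logical Inference Rules}, Elsevier, 1997.

\bibitem{Soa87} R.~I. Soare, \emph{Recursively Enumerable Sets and Degrees}, Springer, 1987.

\end{thebibliography}

\end{document}
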